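\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bd}{\partial\Omega}
\newcommand{\eps}{\varepsilon}

\title{Inner maps of finite entropy \\ in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Inner functions with derivative in the Nevanlinna class form a large family, which Ivrii parametrized by critical structure. We study the corresponding maps $\B^n \to \B^N$ between balls, $n \ge 2$. If $N = n$, they are automorphisms; in fact, a finite angular derivative on a set of positive measure is enough. If $N \le 2n-2$, an inner map with derivative in $H^2$ is totally geodesic, so Huang's linearity theorem holds for Lipschitz maps. In high codimension, rigidity fails at every finite order of smoothness: for each $k$, there is an $N$ such that every finite subset of $\B^n$ is the critical set of a non-rational proper holomorphic map $\B^n \to \B^N$ which is $C^k$ on the closed ball. Thus the smoothness required in Forstneri\v{c}'s rationality theorem must grow with the codimension. The same construction embeds any smoothly bounded strongly pseudoconvex domain in a ball by a map which is $C^k$ up to the boundary.
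\end{abstract}

\section{Introduction}

Pick any $d-1$ points in the unit disk. M.~Heins \cite[Section 29]{heins} showed that they are the critical points of an essentially unique Blaschke product of degree $d$. In response to a question of K.~Dyakonov \cite{dyakonov}, O.~Ivrii \cite{ivrii} extended this theorem to the class $\mathscr J$ of inner functions of {\em finite entropy}, those with derivative in the Nevanlinna class. Up to a M\"obius transformation, $F \in \mathscr J$ is determined by the inner part of $F'$, and the only restriction on this inner part is that its singular measure lives on countably many Beurling-Carleson sets. A parametrization of all inner functions by critical structure was recently completed in \cite{ivrii2, ivrii3}.

In this paper, we ask which inner maps with well-behaved derivatives exist in several variables, and whether their critical points can still be prescribed. Let $\B^n$ be the unit ball of $\C^n$ and $\Sp$ its boundary. A holomorphic map $F: \B^n \to \B^N$ is {\em inner} if its radial limits have norm 1 almost everywhere. We write $\mathscr J(n,N)$ for the set of inner maps whose first partial derivatives belong to the Nevanlinna class. A map has a {\em finite angular derivative} at $\zeta \in \Sp$ if
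$$
\alpha_F(\zeta) := \liminf_{z \to \zeta} \frac{1-|F(z)|^2}{1-|z|^2} < \infty.
$$
Nevanlinna functions have finite radial limits almost everywhere \cite[Section 5.6]{rudin}, so maps in $\mathscr J(n,N)$ have finite angular derivatives almost everywhere. A point $z$ is {\em critical} if $DF(z)$ is not injective. We call $F$ {\em totally geodesic} if it is a linear isometry $\C^n \to \C^N$ followed by an automorphism of $\B^N$. The answer to our question depends on the codimension:

\begin{theorem}
\label{main-thm}
Let $n \ge 2$.

{\em (i)} A holomorphic map $\B^n \to \B^n$ with a finite angular derivative on a set of positive measure is an automorphism. In particular, $\mathscr J(n,n) = \aut(\B^n)$.

{\em (ii)} If $n \le N \le 2n-2$, then every inner map $\B^n \to \B^N$ whose first derivatives lie in the Hardy space $H^2$ is totally geodesic.

{\em (iii)} For every $k \ge 1$, there is an $N = N(n,k)$ with the following property. Any finite set $C \subset \B^n$ is the critical set of a proper holomorphic map $\B^n \to \B^N$ which is of class $C^k$ on the closed ball and is not rational.
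\end{theorem}

Part (i) settles the equidimensional version of Dyakonov's question. It is a measurable form of the theorem of Poincar\'e and Alexander \cite{alexander}, \cite[Chapter 15]{rudin}, in which the map has to take an open piece of the sphere to the sphere. The hypothesis on the angular derivative cannot be dropped, since non-constant inner functions exist in the ball \cite{aleksandrov}.

For proper maps which are $C^2$ on the closed ball, part (ii) is the linearity theorem of X.~Huang \cite{huang}, which followed work of Webster \cite{webster}, Cima and Suffridge \cite{CS} and Faran \cite{faran}. Our version covers $C^1$ and Lipschitz maps. The theorem is false for continuous maps, already when $N = n+1$ \cite{dor, hakim}, and the Whitney map shows that it is false when $N = 2n-1$.

Part (iii) should be compared with a theorem of F.~Forstneri\v{c} \cite{forstneric89}: a proper holomorphic map $\B^n \to \B^N$ of class $C^{N-n+1}$ on the closed ball is rational, with degree bounded in terms of $n$ and $N$. It is a long-standing question whether some fixed amount of smoothness, independent of $N$, already forces rationality. See the survey \cite{survey}, and \cite{HJX}, where $C^3$ is shown to suffice for $N \le n(n+1)/2$. Part (iii) answers this question in the negative. To our knowledge, no non-rational example of class $C^1$ was known. Note also that by B\'ezout's theorem, the degree bound limits the number of isolated critical points. Hence in a fixed codimension, the existence part of Heins' theorem fails for $C^\infty$ maps, while it holds for $C^k$ maps once $N \ge N(n,k)$.

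The construction is not special to the ball:

\begin{theorem}
\label{embedding-thm}
Let $D \subset \C^n$, $n \ge 2$, be a bounded strongly pseudoconvex domain with $C^\infty$ boundary. For every $k \ge 1$, there is a proper holomorphic embedding of $D$ in some ball $\B^N$ which extends to a $C^k$ embedding of $\overline D$.
\end{theorem}

L{\o}w \cite{low} and Forstneri\v{c} \cite{forstneric86} constructed embeddings which are continuous on $\overline D$. Theorem \ref{embedding-thm} cannot be improved to $k = \infty$, even for real-analytic boundaries \cite{forstneric86, faran88}.

\subsection{Strategy}

The two rigidity statements rest on the following lemmas, which are proved in Sections \ref{sec:background} and \ref{sec:lines}. Let $\varphi_a$ be the involution of the ball which exchanges $0$ and $a$. We say that $z \to \zeta$ {\em admissibly} if $z$ stays within a bounded hyperbolic distance of the radius $[0,\zeta)$.

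\begin{lemma}[Blow-ups]
\label{blow-up}
Let $F: \B^n \to \B^N$ be holomorphic and set $G_a = \varphi_{F(a)} \circ F \circ \varphi_a$. For almost every $\zeta$ with $\alpha_F(\zeta) < \infty$, the following holds as $a \to \zeta$ admissibly: $\frac{1-|F(a)|^2}{1-|a|^2} \to \alpha_F(\zeta)$, and every subsequential limit of $G_a$ is a linear isometry.
\end{lemma}

\begin{lemma}[Lines]
\label{lines}
Suppose $n \ge 2$ and $F: \B^n \to \B^N$ has a finite angular derivative on a set of positive measure. If
\begin{equation}
\label{eq:lines}
DF(z)u \wedge D^2F(z)(u,u) = 0, \qquad u \in \C^n,
\end{equation}
at every non-critical point $z$, then $F$ is totally geodesic.
\end{lemma}

Equation (\ref{eq:lines}) says that $F$ takes lines to lines. We first obtain such an equation at the boundary, for complex tangential $u$. It then propagates to the interior along the slices through the origin. Rescaling by automorphisms is a standard device in this subject, see \cite[Chapter 15]{rudin}.

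The existence statements come from a theorem on prescribing the modulus:

\begin{theorem}
\label{modulus-thm}
Let $\Omega \subset \C^n$, $n \ge 2$, be a bounded convex domain whose boundary is $C^\infty$ and has positive principal curvatures. For every $k \ge 1$, there is an $N = N(\Omega, k)$ with the following property. Given a $C^\infty$ function $\Phi: \bd \to [1/2, 1]$ and a finite set $C \subset \Omega$, there is a holomorphic map $F: \Omega \to \C^N$, of class $C^k$ on $\overline\Omega$, such that
$$
|F|^2 = \Phi \ \text{ on } \bd, \qquad DF = 0 \ \text{ on } C.
$$
\end{theorem}

As in \cite{low, forstneric86}, the map $F$ is a sum of peak functions which point in suitably orthogonal directions. Those constructions give no control on derivatives. Here, each stage refines the scale by a factor $K$ and reduces the error by a high power of $K$. Two things make this possible: a high order approximation by sums of squares, and the choice of new directions orthogonal to a long jet of the map built so far. The scheme is modelled on Nash's construction of isometric embeddings \cite{nash}, and the idea of trading codimension for regularity appears in the work of K\"all\'en \cite{kallen}.

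Let us deduce the existence statements right away.

\begin{proof}[Proof of Theorem \ref{main-thm}(iii)]
Choose non-zero polynomials $q_1, \dots, q_n$ whose common zero set is $C$. (In linear coordinates where $z_1$ separates the points of $C$, this is Lagrange interpolation.) Let $G$ be the map with components
$$
\delta q_i^2, \qquad \delta q_i^2 z_j, \qquad \delta q_1^2 e^{z_1}, \qquad 1 \le i,j \le n,
$$
where $\delta > 0$ is so small that $|G|^2 \le 1/2$ on the ball. Then $G$ is not rational, $DG = 0$ on $C$, and $DG$ is injective elsewhere. Take $F$ from Theorem \ref{modulus-thm} with $\Phi = 1 - |G|^2$. The map $(G, F)$ is non-constant and has norm 1 on the sphere, so it is a proper map to a ball. Its critical set is $C$, and its number of components depends only on $n$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding-thm}]
By a theorem of Forn{\ae}ss \cite{fornaess}, there are a domain $\Omega \subset \C^m$ as in Theorem \ref{modulus-thm} and a holomorphic embedding $\Psi$ of a neighbourhood of $\overline D$ in $\C^m$ with $\Psi(D) \subset \Omega$ and $\Psi(\partial D) \subset \bd$. Take $F$ with $|F|^2 = 1 - \delta^2|z|^2$ on $\bd$, where $\delta > 0$ is small. The required embedding is $(\delta \Psi, F \circ \Psi)$.
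\end{proof}

\subsection{Notation}

We write $\langle z, w \rangle = \sum z_i \overline{w_i}$ and $\zeta^\perp = \{u : \langle u, \zeta \rangle = 0\}$. The first and second complex derivatives of $F$ are denoted by $DF(z)u$ and $D^2F(z)(u,u)$. The letter $\sigma$ stands for surface measure, normalized to have unit mass. For a holomorphic map between balls, we set
$$
v_F(z) = \log \frac{1-|F(z)|^2}{1-|z|^2}.
$$
This is the function whose boundary averages are studied in \cite[Section 3]{ivrii}. We use $A \lesssim B$ for an inequality up to a multiplicative constant, and $A \asymp B$ for $A \lesssim B \lesssim A$.

\section{Background on angular derivatives}
\label{sec:background}

We recall some facts from \cite[Sections 2.2 and 8.1]{rudin}. With $s_a = \sqrt{1-|a|^2}$ and $\Pi_a$ the orthogonal projection onto $\C a$,
\begin{equation}
\label{eq:mobius}
\varphi_a(z) = a + \frac{\Lambda_a z}{1 - \langle z, a \rangle}, \qquad \Lambda_a = -s_a^2\, \Pi_a - s_a (I - \Pi_a),
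\end{equation}
\begin{equation}
\label{eq:mobius2}
1 - |\varphi_a(z)|^2 = \frac{(1-|a|^2)(1-|z|^2)}{|1 - \langle z, a \rangle|^2}.
\end{equation}
By (\ref{eq:mobius2}), $v_{G_a} - v_F \circ \varphi_a$ is pluriharmonic. The Schwarz-Pick lemma says that $|\varphi_{F(w)}(F(z))| \le |\varphi_w(z)|$. Since $\log(1-|z|^2)$ is Lipschitz in the hyperbolic metric, so is $v_F$.

\begin{lemma}
\label{pluriharmonic}
If $v_F$ is pluriharmonic, then $F$ is totally geodesic. If moreover $F(0) = 0$, then $F$ is a linear isometry.
\end{lemma}

\begin{proof}
Post-composing with $\varphi_{F(0)}$, we may assume that $F(0) = 0$. Then $v_F \ge 0$ and $v_F(0) = 0$, so $v_F = 0$ and $|F(z)| = |z|$. Averaging $|F|^2$ over the circles $\{e^{i\theta} z\}$ shows that the homogeneous terms of $F$ of degree at least 2 vanish.
\end{proof}

The next estimate is a form of Julia's lemma. From the Schwarz-Pick lemma and (\ref{eq:mobius2}),
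$$
\frac{(1-|F(z)|)^2}{1-|F(z)|^2} \le e^{v_F(w)} \cdot \frac{|1 - \langle z, w \rangle|^2}{1-|z|^2}.
$$
Setting $z = r\xi$ and letting $w \to \xi \in \Sp$ along a minimizing sequence, we get
\begin{equation}
\label{eq:julia}
e^{v_F(r\xi)} \le \frac{4}{(1+r)^2} \cdot \alpha_F(\xi).
\end{equation}
In particular, $\alpha_F > 0$, and $|F(r\xi)| \to 1$ whenever $\alpha_F(\xi)$ is finite.

\begin{proof}[Proof of Lemma \ref{blow-up}]
The sets $E_t = \{\alpha_F < t\}$ are measurable since $\alpha_F$ is lower semicontinuous. The Lebesgue density theorem holds for the non-isotropic balls $\{\xi \in \Sp : |1 - \langle \xi, \zeta \rangle| < \delta\}$, see \cite[Section 5.3]{rudin}. Thus almost every $\zeta$ with $\alpha_F(\zeta) < \infty$ is a density point of $E_t$ for all rational $t > \alpha_F(\zeta)$. Fix such $\zeta$ and $t$.

If $z \to \zeta$ admissibly, then $|1 - \langle z/|z|, \zeta \rangle| \lesssim 1-|z|$. By density, we can find $\xi = \xi(z) \in E_t$ with $|1 - \langle z/|z|, \xi \rangle| = o(1-|z|)$. By (\ref{eq:mobius2}), the hyperbolic distance from $z$ to $|z|\xi$ tends to 0. Hence (\ref{eq:julia}) gives $\limsup v_F(z) \le \log t$. Together with the definition of $\alpha_F$, this shows that $v_F(z) \to \log \alpha_F(\zeta)$.

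It follows that $v_F \circ \varphi_a$ tends to a constant, uniformly on compact sets, as $a \to \zeta$ admissibly. If $G$ is a limit of the maps $G_a$, then $G(0) = 0$ and $v_G$ is a locally uniform limit of pluriharmonic functions. Now apply Lemma \ref{pluriharmonic}.
\end{proof}

\section{Maps which preserve lines}
\label{sec:lines}

In this section, we prove Lemma \ref{lines} and Theorem \ref{main-thm}(i). The first paragraph of the next proof is the classical argument that a map which preserves lines is projective.

\begin{proof}[Proof of Lemma \ref{lines}]
By Lemma \ref{blow-up}, there is a small ball on which $DF$ is injective. On this ball, (\ref{eq:lines}) gives $D^2F(u,u) = DF\, Q(u)$, where $Q$ is quadratic in $u$ and $u_i Q_j = u_j Q_i$. Since $n \ge 2$, it follows that $Q(u) = 2 (\sum b_i u_i) u$ for some holomorphic functions $b_i$. With subscripts on $F$ denoting partial derivatives,
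$$
F_{ij} = b_i F_j + b_j F_i.
$$
Set $m_{ij} = \partial_i b_j - b_i b_j$. For $i \ne j$, the relation $\partial_j F_{ii} = \partial_i F_{ij}$ reads
$$
(2m_{ji} - m_{ij}) F_i - m_{ii} F_j = 0.
$$
Thus $m_{ii} = 0$ and $m_{ij} = 2m_{ji} = 4m_{ij}$, so all the $m_{ij}$ vanish. In particular, $b_i = -\partial_i \log q$ for some holomorphic function $q$. The equations above now say that the second derivatives of $q$ and of $qF$ vanish. Hence $qF = A$ on $\B^n$, with $q$ and $A$ affine.

By (\ref{eq:julia}), the polynomial $|q|^2 - |A|^2$ vanishes on a subset of $\Sp$ of positive measure, and therefore on all of $\Sp$. Being a Hermitian form in $(1,z)$, it equals $c(1-|z|^2)$. Then $|q|^2 e^{v_F} = c$, so $v_F$ is pluriharmonic and Lemma \ref{pluriharmonic} applies.
\end{proof}

\subsection{Propagation along slices}

\begin{lemma}
\label{slices}
Let $\Theta(z,w)$ be a holomorphic function on $\B^n \times \C^n$ which is a homogeneous polynomial in $w$. Suppose that for $\zeta$ in a set $E \subset \Sp$ of positive measure, $\Theta(\lambda \zeta, \overline\zeta) \to 0$ as $\lambda \to 1$ non-tangentially in the unit disk. Then $\Theta \equiv 0$.
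\end{lemma}

\begin{proof}
By Fubini's theorem, for a positive measure set of $\zeta \in \Sp$, the set $\{e^{i\theta} : e^{i\theta} \zeta \in E\}$ has positive length. By homogeneity, the holomorphic function $\lambda \to \Theta(\lambda \zeta, \overline\zeta)$ has non-tangential limit 0 at each point of this set. According to the Lusin-Privalov uniqueness theorem, it vanishes identically. Therefore the real-analytic function $\Theta(z, \overline z)$ vanishes on a set of positive volume, hence everywhere. Comparing power series gives $\Theta \equiv 0$.
\end{proof}

We will apply the lemma to tangent vectors of the form $M \overline \zeta$, where $M$ is an antisymmetric matrix. Such a vector lies in $\zeta^\perp$. Conversely, if $w \ne 0$ and $\sum u_i w_i = 0$, then
\begin{equation}
\label{eq:antisymmetric}
u = Mw \qquad \text{for the antisymmetric matrix} \quad M = (u \overline{w}^{\,T} - \overline{w} u^T)/|w|^2.
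\end{equation}

\subsection{The equidimensional case}

\begin{proof}[Proof of Theorem \ref{main-thm}(i)]
For vectors $u_1, \dots, u_{n-1} \in \C^n$, consider
$$
W_F(z; u_1, \dots, u_{n-1}) = \det \bigl ( D^2F(z)(u_1,u_1), \, DF(z)u_1, \, \dots, \, DF(z)u_{n-1} \bigr ).
$$
Take $\zeta$ as in Lemma \ref{blow-up} and suppose that all $u_i \in \zeta^\perp$. Let $a = \lambda \zeta$, $b = F(a)$ and $G = G_a$. For $u \in \zeta^\perp$, formula (\ref{eq:mobius}) gives $F(a - s_a u) = \varphi_b(G(u))$. Differentiating at $u = 0$, we find
\begin{align*}
-s_a\, DF(a) u & = \Lambda_b\, DG(0) u, \\
s_a^2\, D^2F(a)(u,u) & = \Lambda_b \bigl [ D^2G(0)(u,u) + 2 \langle DG(0)u, b \rangle\, DG(0)u \bigr ].
\end{align*}
The last term does not affect the determinant, and $|\det \Lambda_b| = s_b^{n+1}$. Hence
$$
|W_F(a; u_1, \dots, u_{n-1})| = (s_b/s_a)^{n+1} \, |W_G(0; u_1, \dots, u_{n-1})|.
$$
Let $\lambda \to 1$ non-tangentially. By Lemma \ref{blow-up}, $s_b/s_a$ and $DG(0)$ stay bounded while $D^2G(0) \to 0$. So the left side tends to 0.

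We may therefore apply Lemma \ref{slices} to $\Theta(z,w) = W_F(z; M_1 w, \dots, M_{n-1} w)$, for any antisymmetric matrices $M_i$. Any $n-1$ vectors lie in a common hyperplane, so (\ref{eq:antisymmetric}) shows that $W_F(z; u_1, \dots, u_{n-1}) = 0$ for all $z$ and all $u_i \in \C^n$. If $DF(z)$ is invertible, this forces $D^2F(z)(u_1,u_1)$ and $DF(z)u_1$ to be linearly dependent. The theorem now follows from Lemma \ref{lines}.
\end{proof}

\section{Small codimension}

A complex tangential derivative of a holomorphic function counts as half of an ordinary one. Thus $H^2$ control of one derivative gives two tangential derivatives in $L^2$, and this is just enough to make sense of the Gauss equation. The situation resembles that of $W^{2,2}$ isometric immersions \cite{pakzad}. The dimension count in Step 3 plays the part of Huang's lemma \cite{huang}.

\begin{proof}[Proof of Theorem \ref{main-thm}(ii)]
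{\em Step 1.} Expand $F = \sum P_d$ in homogeneous polynomials. The hypothesis gives $\sum d^2 \|P_d\|^2 < \infty$, with norms taken in $L^2(\Sp)$. Let $\mathcal E$ be the set of orthonormal pairs $(\zeta, y)$, with its unitarily invariant probability measure. If $r^2 + s^2 = 1$, then $r\zeta + s e^{i\theta} y$ is uniformly distributed on $\Sp$. Parseval's identity in $\theta$ yields
$$
\sum_{i=0}^d \frac{r^{2(d-i)} s^{2i}}{(i!)^2} \int_{\mathcal E} |D^iP_d(\zeta)(y, \dots, y)|^2 = \|P_d\|^2.
$$
Taking $s^2 = 1/(d+1)$, we see that for $i = 1,2$, the integral is $\lesssim d^{\,i} \|P_d\|^2$. The functions $D^iP_d(\zeta)(y, \dots, y)$ with different $d$ are orthogonal, as one sees by replacing $\zeta$ with $e^{i\theta}\zeta$.

Let $F^r(z) = F(rz)$. It follows that as $r \to 1$, the restrictions of $DF^r(\zeta)$ and $D^2F^r(\zeta)$ to $\zeta^\perp$ converge in $L^2(\Sp)$ to a linear map $A_\zeta$ and a quadratic map $B_\zeta$ from $\zeta^\perp$ to $\C^N$.

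\medskip

{\em Step 2.} Let $\mathcal C$ be the Cayley transform from $\{(x,w) \in \C^{n-1} \times \C : \im w > |x|^2\}$ onto $\B^n$. For $u \in \C^{n-1}$, the vector field
$$
X_u = \sum_j u_j \bigl (\partial_{x_j} + 2i\, \overline{x_j}\, \partial_w \bigr)
$$
is tangent to the boundary $\{\im w = |x|^2\}$. If $u \perp u'$, then $X_u$ commutes with $\overline{X_{u'}}$. Since $f = F^r \circ \mathcal C$ is holomorphic up to this boundary, we get
\begin{equation}
\label{eq:gauss}
X_u^{\,l}\, \overline{X_{u'}}^{\,m} |f|^2 = \langle X_u^{\,l} f, X_{u'}^{\,m} f \rangle, \qquad 0 \le l, m \le 2, \quad u \perp u'.
\end{equation}
At the boundary point corresponding to $\zeta \in \Sp$, let $y = y(u)$ be the image of $X_u$ under $D\mathcal C$. The map $u \to y$ is a linear isomorphism onto $\zeta^\perp$. The coefficients of $X_u$ are antiholomorphic and $\mathcal C$ takes lines to lines, so
$$
X_u f = DF^r(\zeta) y, \qquad X_u^2 f = D^2F^r(\zeta)(y,y) + c\, DF^r(\zeta) y,
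$$
where $c$ is a smooth function which does not depend on $r$.

Let $r \to 1$ in (\ref{eq:gauss}), with $(l,m) \ne (0,0)$. As $F$ is inner, the left side tends to 0 in the sense of distributions. By Step 1, the right side converges in $L^1_{\rm loc}$, so its limit vanishes almost everywhere. We use this for a countable dense set of orthogonal pairs $(u,u')$ and extend by continuity. The conclusion is that for almost every $\zeta$, the subspaces
$$
V(u) = \operatorname{span} \bigl \{ A_\zeta(y(u)), \, B_\zeta(y(u)) \bigr \} \subset \C^N
$$
are orthogonal to $F(\zeta)$, and $V(u) \perp V(u')$ whenever $u \perp u'$.

\medskip

{\em Step 3.} Suppose that for such a $\zeta$, the polynomial $A_\zeta \wedge B_\zeta$ is not identically zero. For a generic orthonormal basis $u_1, \dots, u_{n-1}$, each $V(u_j)$ is then two-dimensional. These planes are orthogonal to one another and to the unit vector $F(\zeta)$, so $N \ge 2n-1$, contrary to assumption. Hence $A_\zeta \wedge B_\zeta = 0$ almost everywhere.

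For an antisymmetric matrix $M$, put $\Theta(z,w) = DF(z)Mw \wedge D^2F(z)(Mw,Mw)$. We have shown that $\int_\Sp |\Theta(r\zeta, \overline\zeta)|\, d\sigma \to 0$ as $r \to 1$. By subharmonicity on slices, this integral is non-decreasing in $r$, so it vanishes. As in Lemma \ref{slices}, $\Theta \equiv 0$. By (\ref{eq:antisymmetric}), this is (\ref{eq:lines}), and Lemma \ref{lines} finishes the proof.
\end{proof}

\begin{remark}
We do not know whether $H^2$ can be replaced by the Nevanlinna class when $n < N \le 2n-2$.
\end{remark}

\section{Sums of squares}
\label{sec:squares}

We turn to Theorem \ref{modulus-thm}. Fix $\Omega$ and $k$, and set
\begin{equation}
\label{eq:exponents}
\beta = 2k+1, \qquad J = 2\beta+1, \qquad L = (2n+2)J, \qquad P = 2L.
\end{equation}
From now on, {\em implicit constants depend only on $\Omega$ and $k$}. In particular, they do not depend on the scales $r, s \in (0,1]$, on the large parameter $K$ introduced below, or on the target dimension $N$. The letters $a, b, x$ denote points of $\bd$.

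\subsection{Peak functions}

Let $\nu_a$ be the outer unit normal at $a$. For $z \in \C^n$, define
$$
\ell_a(z) = \langle a - z, \nu_a \rangle, \qquad d(a,z) = |z-a| + |\ell_a(z)|^{1/2}, \qquad \omega_r(a,z) = 1 + \frac{d(a,z)}{r},
$$
and $D(a,r) = \{z \in \C^n : d(a,z) < r\}$. The set $D(a,r)$ has size $r^2$ in the complex normal direction and size $r$ in the others. By convexity, $\re \ell_a(z) \gtrsim |z-a|^2$ on $\overline\Omega$, so $d(a,b)^2 \asymp |\ell_a(b)|$. We also have
\begin{equation}
\label{eq:cocycle}
|\ell_a(z) - \ell_a(b) - \ell_b(z)| = |\langle b-z, \nu_a - \nu_b \rangle| \lesssim |a-b|\,|b-z|.
\end{equation}
It follows that $d(a,b) \asymp d(b,a)$ and $d(a,z) \lesssim d(a,b) + d(b,z)$, and hence that $\omega_r(a,z) \lesssim \omega_r(a,b)\, \omega_r(b,z)$. Since $\sigma(\bd \cap D(a,r)) \asymp r^{2n}$, for $2n+1 \le \kappa \le 4P$ and $R \gtrsim 1$,
\begin{equation}
\label{eq:tails}
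\int_{\{a \,:\, \omega_r(a,x) \ge R\}} \omega_r(a,x)^{-\kappa}\, d\sigma(a) \lesssim r^{2n} R^{2n-\kappa}.
\end{equation}

Since $\re \ell_a(x) \ge 0$, we have $|r^2 + \ell_a(x)| \asymp r^2 + d(a,x)^2$. For $z \in D(x, \gamma r)$ with $\gamma \le 1$, (\ref{eq:cocycle}) gives $|\ell_a(z) - \ell_a(x)| \lesssim \gamma (r^2 + d(a,x)^2)$. We can therefore fix $\gamma > 0$ so small that
\begin{equation}
\label{eq:peak}
|1 + \ell_a(z)/r^2| \asymp \omega_r(a,x)^2, \qquad z \in D(x, \gamma r).
\end{equation}
Our peak functions are
$$
p_{a,r}(z) = \bigl (1 + \ell_a(z)/r^2 \bigr)^{-P}.
$$
They are holomorphic on $\Omega_r = \Omega \cup \bigcup_x D(x, \gamma r)$. This set contains a Euclidean neighbourhood of $\overline\Omega$ of width $\asymp r^2$.

\subsection{Smoothness at a given scale}

Near $x$, the boundary is a graph
$$
\psi_x(\xi, t) = x + \xi + \bigl (\rho_x(\xi,t) + it \bigr) \nu_x, \qquad \xi \in \nu_x^\perp, \quad t \in \mathbb R,
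$$
where the real function $\rho_x$ vanishes to second order at the origin. In these coordinates, $d(x, \psi_x(\xi,t)) \asymp |\xi| + |t|^{1/2}$. Let $\psi_{x,r}(\xi,t) = \psi_x(r\xi, r^2 t)$. We restrict it to a closed ball $U$ around the origin, whose fixed radius is so small that $\psi_{x,r}(U) \subset D(x, \gamma r/2)$. For a function $g$ on $\bd$, set
$$
\|g\|_{x,r} = \max_{0 \le i \le J}\, \sup_U |\nabla^i (g \circ \psi_{x,r})|, \qquad \|g\|_r = \sup_x \|g\|_{x,r}.
$$
These norms are submultiplicative up to a constant, and $\|g\|_r \lesssim \|g\|_{C^J(\bd)}$.

In the rescaled coordinates $z = x + r\xi + r^2 w \nu_x$, the set $D(x, \gamma r)$ has unit size and $\psi_{x,r}$ has uniformly bounded derivatives. By Cauchy's estimates, any two holomorphic maps $f_1, f_2: D(x, \gamma r) \to \C^N$ satisfy
\begin{equation}
\label{eq:cauchy}
\| \langle f_1, f_2 \rangle \|_{x,r} \lesssim \sup_{D(x,\gamma r)} |f_1| \cdot \sup_{D(x,\gamma r)} |f_2|.
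\end{equation}
In particular, $\bigl \|\, |p_{a,r}|^2 \bigr \|_{x,r} \lesssim \omega_r(a,x)^{-4P}$.

\begin{lemma}
\label{taylor}
Let $s \le r$ and $a \in \bd$.

{\em (i)} If $\|g\|_r \le 1$, there is a polynomial $\tau$ in $z, \overline z$ with $\|\tau\|_{C^{4J}(\bd)} \lesssim r^{-2J}$ such that
$$
\|g - \tau\|_{a,s} \lesssim (s/r)^J, \qquad |g(b) - \tau(b)| \lesssim (s/r)^J \omega_s(a,b)^{2J}, \quad b \in \bd.
$$

{\em (ii)} Suppose $f: \Omega_r \to \C^N$ is holomorphic and $|f| \le 1$. If $T_a f$ is its Taylor polynomial of degree $L-1$ at $a$, then
$$
|f(z) - T_a f(z)| \lesssim (s/r)^L \omega_s(a,z)^{2L}, \qquad z \in \Omega_r.
$$
\end{lemma}

\begin{proof}
(i) Let $\tau$ be the Taylor polynomial of $g \circ \psi_{a,r}$ of degree $J-1$ at the origin. We view it as a function of $z$ through the real-affine coordinates
$$
\xi = r^{-1}\bigl (z - a - \langle z-a, \nu_a \rangle \nu_a \bigr), \qquad t = r^{-2} \im \langle z-a, \nu_a \rangle.
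$$
The first two bounds follow from Taylor's theorem, since $\psi_{a,s}$ is $\psi_{a,r}$ precomposed with a linear map of norm at most $s/r$. Put $\delta = d(a,b)/r$, so that $|\xi| \le \delta$ and $|t| \le \delta^2$ at $b$. If $\delta$ is small, then $b \in \psi_{a,r}(U)$ and $|g(b) - \tau(b)| \lesssim \delta^J$. Otherwise, $|g(b)| + |\tau(b)| \lesssim \delta^{2J}$. It remains to note that $\delta \le (s/r)\, \omega_s(a,b)$.

(ii) By Cauchy's estimates, in the rescaled coordinates, the derivatives of $f$ up to order $L$ are $O(1)$ on $D(a, \gamma r/2)$. The same two cases give $|f(z) - T_af(z)| \lesssim \delta^L + \delta^{2L}$ with $\delta = d(a,z)/r$.
\end{proof}

\subsection{An averaging operator}

For $z \in \bd$, define
$$
m_s(z) = \frac{1}{s^{2n}} \int_{\bd} |p_{a,s}(z)|^2 d\sigma(a), \qquad
\mathcal A_s g(z) = \frac{1}{s^{2n} m_s(z)} \int_{\bd} g(a) |p_{a,s}(z)|^2 d\sigma(a).
$$
By (\ref{eq:tails}) and (\ref{eq:peak}), $m_s \asymp 1$.

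\begin{lemma}
\label{averaging}
For $i \le 4J$, we have $\|m_s\|_{C^i(\bd)} \lesssim 1$ and
$$
\|g - \mathcal A_s g\|_{C^i(\bd)} \lesssim s\, \|g\|_{C^{i+1}(\bd)}.
$$
\end{lemma}

\begin{proof}
Split the integrals using a fixed smooth cutoff around the diagonal $a = z$. Away from the diagonal, $|p_{a,s}(z)|^2$ and its derivatives in $z$ are $O(s^{4P})$, which is negligible.

Near the diagonal, we work locally in $z$, identify $\nu_z^\perp$ with $\C^{n-1}$ by a smooth unitary frame, and substitute $a = \psi_z(\xi,t)$. The cutoff, the Jacobian and the function $\lambda(z, \xi, t) = \ell_a(z)$ are smooth in all variables. For every $z$, both $\lambda$ and its first derivatives in $\xi$ vanish at $(\xi,t) = 0$. The same is then true for all $z$-derivatives of $\lambda$, which are consequently $O(|\xi|^2 + |t|)$. By (\ref{eq:peak}), $|1 + \lambda/s^2| \asymp 1 + (|\xi|^2 + |t|)/s^2$. Hence each $z$-derivative of $|1 + \lambda/s^2|^{-2P}$ of order at most $4J$ is
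$$
O \Bigl ( \bigl (1 + (|\xi|^2 + |t|)/s^2 \bigr)^{-2P} \Bigr ).
$$
The integral of this bound is $O(s^{2n})$, which proves the estimate for $m_s$. The $z$-derivatives of $g(\psi_z(\xi,t)) - g(z)$ of order at most $i$ are $O \bigl ( (|\xi| + |t|) \|g\|_{C^{i+1}} \bigr )$. The extra factor $|\xi| + |t|$ improves the integral to $O(s^{2n+1})$, which proves the second estimate.
\end{proof}

We will also use that $\mathcal A_s$ respects polynomial growth. Namely, if $|u(b)| \le \omega_s(x,b)^{2J}$ on $\bd$, then (\ref{eq:tails}), (\ref{eq:cauchy}) and the bound on $m_s$ give
\begin{equation}
\label{eq:growth}
|\mathcal A_s u(b)| \lesssim \omega_s(x,b)^{2J}, \qquad \|\mathcal A_s u\|_{x,s} \lesssim 1.
\end{equation}

\subsection{Approximation to high order}

Let $K$ be a large number, $s = r/K$ and $\eta = K^{-J}$. Choose a maximal set $X \subset \bd$ such that $d(a,b) \ge \eta s$ for all distinct $a, b \in X$. The usual packing argument and (\ref{eq:tails}) show that for $2n+1 \le \kappa \le 4P$ and $R \gtrsim 1$,
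\begin{equation}
\label{eq:net}
\sum_{a \in X, \ \omega_s(a,x) \ge R} \omega_s(a,x)^{-\kappa} \lesssim \eta^{-2n} R^{2n-\kappa}, \qquad
\#\{a \in X : d(a,x) \le Ks\} \lesssim (K/\eta)^{2n}.
\end{equation}

\begin{lemma}
\label{squares}
Suppose $h \ge 1/4$ and $\|h\|_r \le 2$. If $K$ is large enough, depending only on $\Omega$ and $k$, then there are weights $0 \le w_a \lesssim \eta^{2n}$ such that
$$
\Bigl \| h - \sum_{a \in X} w_a |p_{a,s}|^2 \Bigr \|_s \lesssim K^{-J}.
$$
\end{lemma}

\begin{proof}
Write $\mathcal A = \mathcal A_s$ and $g = h/m_s$. By Lemma \ref{averaging}, $g \asymp 1$ and $\|g\|_r \lesssim 1$. We invert $\mathcal A$ by a truncated Neumann series:
$$
\mathcal Q = \sum_{i=0}^{3J-1} (I - \mathcal A)^i, \qquad w = \mathcal Q g, \qquad g - \mathcal A w = (I - \mathcal A)^{3J} g.
$$
Since $|g(a) - g(b)| \lesssim d(a,b)/r$, we have $|g - \mathcal A g| \lesssim 1/K$, and so $|w - g| \lesssim 1/K$. Thus $0 \le w \lesssim 1$ for large $K$.

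Fix $x$, and let $\tau$ be the polynomial which Lemma \ref{taylor}(i) provides for $g$ at $x$. Then
$$
g - \mathcal A w = (I - \mathcal A)^{3J} \tau + (g - \tau) - \mathcal A \mathcal Q (g - \tau).
$$
By Lemma \ref{averaging}, the first term has $C^J(\bd)$ norm $\lesssim s^{3J} r^{-2J} \le K^{-J}$. By Lemma \ref{taylor}(i) and (\ref{eq:growth}), the other two terms are $O(K^{-J})$ in the norm $\| \cdot \|_{x,s}$. Multiplying by $m_s$, we obtain
\begin{equation}
\label{eq:continuous}
\Bigl \| h - s^{-2n} \int_{\bd} w(b) |p_{b,s}|^2 d\sigma(b) \Bigr \|_s \lesssim K^{-J}.
\end{equation}

It remains to replace the integral by a sum. Partition $\bd$ into Borel sets $E_a$, $a \in X$, so that $d(a,b) \lesssim \eta s$ for $b \in E_a$. Put $w_a = s^{-2n} \int_{E_a} w \, d\sigma \lesssim \eta^{2n}$. For $b \in E_a$ and $z \in D(x, \gamma s)$, (\ref{eq:cocycle}) gives $|\ell_a(z) - \ell_b(z)| \lesssim \eta s^2 \omega_s(b,x)$. By (\ref{eq:peak}), $|p_{a,s}(z) - p_{b,s}(z)| \lesssim \eta\, \omega_s(b,x)^{-2P}$, and so by (\ref{eq:cauchy}),
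$$
\bigl \|\, |p_{a,s}|^2 - |p_{b,s}|^2 \bigr \|_{x,s} \lesssim \eta\, \omega_s(b,x)^{-4P}.
$$
Integrating against $s^{-2n} w(b)\, d\sigma(b)$, we see that the sum differs from the integral in (\ref{eq:continuous}) by $O(\eta) = O(K^{-J})$.
\end{proof}

\section{The iterative scheme}

We now prove Theorem \ref{modulus-thm}. The parameters are chosen in the following order: first $K$ and then $N$, both depending only on $\Omega$ and $k$, and finally a small initial scale $r_0$, which may also depend on $\Phi$ and $C$. Let
$$
\eta = K^{-J}, \qquad r_j = r_0 K^{-j}, \qquad \eps_j = K^{-2\beta j}.
$$
We will construct holomorphic maps $f_j: \Omega_{r_j} \to \C^N$, $j \ge 1$, with
\begin{equation}
\label{eq:size}
|f_j| \le c_0\, \eta^{-n} \sqrt{\eps_{j-1}} \ \text{ on } \Omega_{r_j}, \qquad Df_j = 0 \ \text{ on } C,
\end{equation}
where $c_0$ depends only on $\Omega$ and $k$. The partial sums $F_j = f_1 + \dots + f_j$ will satisfy
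\begin{equation}
\label{eq:deficit}
\Phi - |F_j|^2 = \eps_j h_j \ \text{ on } \bd, \qquad h_j \ge 1/2, \qquad \|h_j\|_{r_j} \le 3/2.
\end{equation}
For $r_0$ small, (\ref{eq:deficit}) holds with $F_0 = 0$ and $h_0 = \Phi$.

\begin{proof}[Proof of Theorem \ref{modulus-thm}]
{\em Step 1. The new term.} Suppose that $f_1, \dots, f_j$ have been constructed. Write $r = r_j$, $s = r_{j+1}$ and $\eps = \eps_j$. Lemma \ref{squares}, applied to $h = h_j - K^{-2\beta}$, gives a net $X$ and weights $w_a$. We abbreviate $p_a = p_{a,s}$.

We choose unit vectors $e_a \in \C^N$, $a \in X$, one at a time, subject to two conditions:
\begin{enumerate}
\item[(a)] $e_a$ is orthogonal to all coefficients of the Taylor polynomial $T_a F_j$ of degree $L-1$;
\item[(b)] $e_a \perp e_b$ whenever $a \ne b$ and $d(a,b) \le Ks$.
\end{enumerate}
By (\ref{eq:net}), each vector has to satisfy at most $L^n + O((K/\eta)^{2n})$ linear equations. This bound does not depend on $j$ or $r_0$, and we take $N$ to be larger. Set
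$$
f = \sqrt{\eps} \sum_{a \in X} \sqrt{w_a}\, p_a\, e_a.
$$
By (\ref{eq:peak}), (\ref{eq:net}) and the maximum principle, $|f| \le (c_0 - 1)\, \eta^{-n} \sqrt\eps$ on $\Omega_s$ for some constant $c_0$ which depends only on $\Omega$ and $k$. This defines $c_0$.

\medskip

{\em Step 2. Interaction between new peaks.} If $a \ne b$ and $\langle e_a, e_b \rangle \ne 0$, then by (b), for any $x \in \bd$, at least one of $\omega_s(a,x)$ and $\omega_s(b,x)$ is $\gtrsim K$. From (\ref{eq:cauchy}) and (\ref{eq:net}),
\begin{equation}
\label{eq:quadratic}
\Bigl \|\, |f|^2 - \eps \sum_a w_a |p_a|^2 \Bigr \|_{x,s}
\lesssim \eps\, \eta^{2n} \cdot \eta^{-2n} \cdot \eta^{-2n} K^{2n-2P} \le \eps K^{-J}.
\end{equation}
The last inequality holds since $2P \ge 2nJ + 2n + J$.

\medskip

{\em Step 3. Interaction with the old map.} By (a),
$$
\langle f, F_j \rangle = \sqrt\eps \sum_a \sqrt{w_a}\, \bigl \langle p_a e_a, \, F_j - T_a F_j \bigr \rangle.
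$$
For $1 \le i \le j$, we have $\sqrt{\eps_{i-1}} = \sqrt\eps\, K^{\beta(j+1-i)}$ and $s/r_i = K^{-(j+1-i)}$. We apply Lemma \ref{taylor}(ii) to each $f_i$ at its own scale $r_i$. On $D(x, \gamma s)$, this gives
$$
|F_j - T_aF_j| \lesssim \eta^{-n} \sqrt\eps \sum_{m \ge 1} K^{(\beta - L)m}\, \omega_s(a,x)^{2L}
\lesssim \eta^{-n} \sqrt\eps\, K^{\beta-L}\, \omega_s(a,x)^{2L}.
$$
Using (\ref{eq:cauchy}), (\ref{eq:net}) and the values (\ref{eq:exponents}), we obtain
\begin{equation}
\label{eq:linear}
\| \langle f, F_j \rangle \|_{x,s} \lesssim \eps K^{\beta - L} \sum_a \omega_s(a,x)^{2L-2P}
\lesssim \eps K^{\beta - L + 2nJ} \le \eps K^{-J}.
\end{equation}

\medskip

{\em Step 4. The critical points.} In this step only, $c'$ denotes constants which may depend on $K$ and $C$, but not on $j$ or $r_0$. On a fixed compact neighbourhood of $C$ in $\Omega$, we have $|p_a| \le c' s^{2P}$. Since $\# X \le c' s^{-2n}$ and $s^\beta \le \sqrt\eps$, on this neighbourhood,
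$$
|f| \le c' \sqrt\eps\, s^{2P-2n} \le c' \eps s.
$$
By Hermite interpolation, there is a polynomial map $q$ with $Dq = Df$ on $C$ and $|q| \le c' \eps s$ on $\Omega_1$. Put $f_{j+1} = f - q$. Since $|F_j| + |f| \le c'$ on $\Omega_s$, (\ref{eq:cauchy}) gives
$$
\bigl \|\, |F_{j+1}|^2 - |F_j + f|^2 \bigr \|_s \le c' \eps s.
$$
If $r_0$ is small enough, then for every $j$, the right side is at most $\eps K^{-J}$ and $|q| \le \sqrt\eps$. In particular, $f_{j+1}$ satisfies (\ref{eq:size}).

\medskip

{\em Step 5. Closing the induction.} On $\bd$,
$$
\Phi - |F_j + f|^2 = \eps h_j - |f|^2 - 2 \re \langle f, F_j \rangle.
$$
Combining Lemma \ref{squares} with (\ref{eq:quadratic}), (\ref{eq:linear}) and Step 4, we arrive at
$$
\bigl \| \Phi - |F_{j+1}|^2 - \eps K^{-2\beta} \bigr \|_s \lesssim \eps K^{-J}.
$$
As $\eps K^{-2\beta} = \eps_{j+1}$ and $J = 2\beta+1$, this says that $\|h_{j+1} - 1\|_{r_{j+1}} \lesssim 1/K$. The implicit constant depends only on $\Omega$ and $k$. We may therefore fix $K$, once and for all, so that (\ref{eq:deficit}) passes from $j$ to $j+1$.

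\medskip

{\em Step 6. Convergence.} The set $\Omega_{r_j}$ contains a neighbourhood of $\overline\Omega$ of width $\asymp r_j^2$. By (\ref{eq:size}) and Cauchy's estimates,
$$
\|f_j\|_{C^k(\overline\Omega)} \lesssim \eta^{-n} \sqrt{\eps_{j-1}}\; r_j^{-2k} = \eta^{-n} K^\beta r_0^{-2k} \cdot K^{-j},
$$
because $\beta = 2k+1$. Hence $F = \sum f_j$ converges in $C^k(\overline\Omega)$ to a map which is holomorphic in $\Omega$. By (\ref{eq:size}), $DF = 0$ on $C$, and by (\ref{eq:deficit}), $|F|^2 = \Phi$ on $\bd$.
\end{proof}

\begin{remark}
Let $N_k$ be the least $N$ for which there is a non-rational proper holomorphic map $\B^n \to \B^N$ of class $C^k$ on the closed ball. Theorem \ref{main-thm} shows that $N_k$ is finite and that $N_1 \ge 2n-1$, while $N_k \ge n+k$ by \cite{forstneric89}. The upper bound given by our proof is very large, and we have not determined the true rate of growth.
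\end{remark}

\end{document}
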